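\documentclass[11pt,leqno]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Ba}{\mathbb B}
\newcommand{\Exp}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\bx}{\mathbf x}
\newcommand{\be}{\mathbf e}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}

\title{Robust satisfiability of Quantum 2-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An instance of Quantum 2-SAT is a weighted average of positive semidefinite
terms, each of norm at most one and acting on at most two qubits. If its ground
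energy is zero, then a ground state can be found in polynomial time. An algorithm
is called robust if, on instances of ground energy at most $\eps$, it finds a
state of energy at most $g(\eps)$, where the loss $g(\eps)$ tends to zero with
$\eps$ and does not depend on the number of qubits.

We give a robust algorithm for Quantum 2-SAT on arbitrary interaction graphs. It
is classical and randomized, it outputs a product of one- and two-qubit states,
and its loss is $\exp(-\Omega(\sqrt{\log(1/\eps)}))$. We also show that this loss
is optimal, up to the constant in the exponent, for all states prepared by
circuits of constant depth. Thus the polynomial loss known for classical 2-SAT
cannot be achieved with such states. The proof has two parts. The first turns a
low-energy state into an almost unentangled one by means of a satisfiable 2-CNF
formula. The second rounds a semidefinite relaxation using randomly perturbed
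barycentres in hyperbolic space.
\end{abstract}

\section{Introduction}

Local Hamiltonians are the quantum counterpart of constraint satisfaction
problems (CSPs). Variables become qubits, constraints become positive
semidefinite operators, and the least weight of violated constraints becomes the
ground energy. When each operator acts on at most two qubits we obtain
{\sc Quantum 2-Sat}, which contains {\sc 2-Sat} as its diagonal case. Bravyi
\cite{Bra06} showed that one can decide in polynomial time whether the ground
energy is zero, that is, whether the Hamiltonian is \emph{frustration-free}.
Estimating the ground energy to inverse polynomial accuracy is QMA-complete
\cite{KKR06}.

Between these two tasks lie the \emph{almost satisfiable} instances. An exact
algorithm says nothing about them, since a small perturbation of the terms
typically destroys frustration-freeness. Following the terminology for CSPs, call
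an algorithm \emph{robust} with \emph{loss} $g$ if it finds a state of energy at
most $g(\eps)$ whenever the normalised ground energy is at most $\eps$, and
$g(\eps)\to0$ as $\eps\to0$. Does {\sc Quantum 2-Sat} have a robust algorithm? Do
its almost satisfiable instances even have low-energy states with a short
classical description? If so, what is the loss?

\subsection*{Related Work}

Zwick \cite{Zwi98} gave a robust algorithm for {\sc 2-Sat} with loss
$O(\eps^{1/3})$, which Charikar, Makarychev and Makarychev \cite{CMM09} improved
to $O(\sqrt\eps)$. Barto and Kozik \cite{BK16} determined which CSPs on a finite
domain have robust algorithms.

The case $\eps=0$ of {\sc Quantum 2-Sat} is well understood. Chen, Chen, Duan, Ji
and Zeng \cite{CCD11} proved that a satisfiable instance has a solution that is a
product of one- and two-qubit states. Such a solution can be found with linearly
many arithmetic operations \cite{ASSZ18,BG16}. These arguments use exact ranks
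and exact propagation along arbitrarily long paths. De Beaudrap, Osborne and
Eisert \cite{BOE10} described the ground spaces by tree tensor networks, and
raised the possibility of using these to simulate almost frustration-free models.

For $\eps>0$, arbitrarily small additive error can be achieved under assumptions
on the interaction graph. For example, there is an approximation scheme for planar
graphs of bounded degree \cite{BBT09}, and product states are nearly optimal on
graphs of large degree \cite{BH16}. For general graphs there are constant-factor
approximations to the satisfied weight \cite{GK12,HLP20,PT21}, such as the factor
$0.764$ of \cite{PT21} for constraints of rank one. The loss that these guarantee
does not vanish with $\eps$. To our knowledge, no vanishing loss was known on
general graphs, even for the existence of a state of bounded circuit depth.

\subsection*{Our Contribution}

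We prove that {\sc Quantum 2-Sat} has a robust algorithm with loss
$\exp(-\Omega(\sqrt{\log(1/\eps)}))$, and that no state of constant circuit depth
can do better in general. The upper bound is obtained as follows.
\begin{enumerate}
\item Take a state of energy $\eps$ and measure a sparse random set of qubits.
After we discard terms of small total weight, each qubit is noticeably correlated
with only boundedly many others.
\item Show that a 2-CNF formula, whose literals say that a qubit lies in a given
cap of the Bloch sphere, is now satisfiable. Turn a solution into a low-energy
product of one- and two-qubit states.
\item Knowing that such a state exists, find a comparable one by rounding a
semidefinite programming (SDP) relaxation.
\end{enumerate}
Steps 1 and 2 occur only in the analysis. The loss is determined by step 2: along
a chain of $L$ implications the error grows by a bounded factor for each of
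$O(\log L)$ halvings, rather than for each implication. Step 3 has polynomial loss.

Several ingredients come from earlier work. Measuring random qubits to reduce
correlations is due to Brand\~ao and Harrow \cite{BH16}, and we use it in the form
of Montanari's pinning argument \cite{Mon08}. Composition of constraints is from
\cite{Bra06}, and the halving of chains is as in Frink's metrization lemma
\cite{Fri37}. Discarding constraints to reach a consistency condition is the
method of Barto and Kozik \cite{BK16} and of Dalmau et al.\ \cite{DKK19}. From
\cite{DKK19} we also take the technique of treating variables with concentrated SDP
weight as in {\sc 2-Sat}, and those with spread weight as in a unique game. There
the domain is finite and the bijective constraints are permutations. Here they are
M\"obius maps, which in general preserve neither the metric of the sphere nor any
finite set. We handle them with the conformal barycentre of Douady and Earle
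\cite{DE86}, a Gaussian perturbation as in \cite{CMM09}, and Gaussian projection as
in \cite{GW95}. The lower bound uses the East model, whose combinatorics and
spectral gap were studied in \cite{CDG01,AD02}. It is related to the
Nullstellensatz degree bound for induction \cite{BP98}.

\subsubsection*{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:main} states the
results. Section~\ref{sec:coarse} introduces the consistency notion shared by the
two halves of the upper bound. Sections~\ref{sec:ovA} and~\ref{sec:ovB} describe
the two constructions, and Sections~\ref{sec:pfA} and~\ref{sec:pfB} analyse them.
Section~\ref{sec:final} combines them and proves the lower bound.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hamiltonians}

An \emph{instance} is an operator $H=\sum_e w_eh_e$ on $n\ge2$ qubits, where
$w_e\ge0$, $\sum_ew_e\le1$, and each \emph{term} $h_e$ acts on at most two qubits
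and satisfies $0\preceq h_e\preceq I$. The \emph{energy} of a state $\rho$ is
$\tr H\rho$, and $E_0(H)$ is the least energy. A \emph{product state} is a tensor
product of pure one-qubit states. A \emph{paired state} is a tensor product of pure
states on one or two qubits each. We write $\rho_u,\rho_{uv}$ for marginals and
$\Delta_{uv}=\rho_{uv}-\rho_u\otimes\rho_v$. Two qubits are \emph{correlated} if
$\Delta_{uv}\ne0$.

We use the gentle measurement lemma in the following form. If $X,Y$ are disjoint
sets of qubits and $\rho_X$ has an eigenvector $\chi$ with eigenvalue at least
$1-t$, then
\begin{equation}\label{eq:gentle}
\bigl\|\rho_{XY}-|\chi\rangle\langle\chi|\otimes\rho_Y\bigr\|_1=O(\sqrt t).
\end{equation}
Other matrix norms are Frobenius norms, unless stated otherwise. All implicit
constants are absolute. Our numerical steps need only polynomially many bits of
precision, and we ignore their rounding errors.

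\subsection{Forms}

Let $\Sp$ be the set of unit vectors in $\mathbb C^2$ up to phase. The metric
$d(z,z')=|\det(z,z')|$ is half the Euclidean distance between Bloch vectors. The
\emph{cap} $B(a,r)=\{z:d(z,a)\le r\}$ has uniform measure $r^2$ for $r\le1$. An
\emph{$r$-net} is a set of $O(r^{-2})$ points whose caps of radius $r$ cover $\Sp$.
A nonzero linear form $\ell$ on $\mathbb C^2$ has one \emph{root} $a\in\Sp$, and
$|\ell(z)|=\|\ell\|\,d(z,a)$.

A \emph{form} on an ordered pair $(u,v)$ of distinct qubits is a linear functional
on $\mathbb C^2\otimes\mathbb C^2$. We write it as
$\ph(z,z')=z^{\mathsf T}\Phi z'$ and put $\|\ph\|=\|\Phi\|$. Transposition turns it
into a form on $(v,u)$. If $\|\ph\|=1$, then $|\ph(z,z')|$ is $1$-Lipschitz in each
argument, and for some $a\in\Sp$
\begin{equation}\label{eq:pole}
\|\ph(z,\cdot)\|\ge d(z,a)/\sqrt2\qquad\text{for all }z.
\end{equation}
By diagonalising the terms and dividing the weights by $4$, we may assume that
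$h_e=\ph_e^\dagger\ph_e$ for a unit form $\ph_e$. This changes energies by a
constant factor. A product state $(z_v)$ then has energy
$\sum_ew_e|\ph_e(z_u,z_v)|^2$.

The \emph{composite} $\ph\circ\ph'$ has matrix $\Phi J\Phi'$, where
$J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Composition is
associative and $\|\ph\circ\ph'\|\le\|\ph\|\|\ph'\|$. If $y$ is the root of
$\ph(z,\cdot)\ne0$, then
\begin{equation}\label{eq:comp}
|(\ph\circ\ph')(z,z')|=\|\ph(z,\cdot)\|\,|\ph'(y,z')|,
\end{equation}
and symmetrically in the second argument. Given a state $\rho$, the \emph{error}
of a form on $(u,v)$ is $N(\ph)=(\tr\ph^\dagger\ph\,\rho_{uv})^{1/2}$. This is a
seminorm, bounded by $\|\ph\|$.

\begin{lemma}\label{lem:comp}
\begin{enumerate}
\item[(a)] If $u,v,x$ are distinct and $\ph,\ph'$ are forms on $(u,v),(v,x)$, then
$N(\ph\circ\ph')\le\|\ph'\|N(\ph)+\|\ph\|N(\ph')$.
\end{enumerate}
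If the second largest eigenvalue of $\rho_{uv}$ is at least $\gamma>0$, then also:
\begin{enumerate}
\item[(b)] There are $z,z'\in\Sp$ with $|\ph(z,z')|\le\gamma^{-1/2}N(\ph)$ for
every form $\ph$ on $(u,v)$.
\item[(c)] Unit forms $\ph_1,\ph_2,\ph_3$ on $(u,v),(v,u),(u,v)$ satisfy
$N(\ph_1\circ\ph_2\circ\ph_3)\le2\gamma^{-1/2}\sum_iN(\ph_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $z,y,z'\in\mathbb C^2$, Cramer's rule gives
\[
(\ph\circ\ph')(z,z')\,y=\ph(z,y)\,J\Phi'z'-\ph'(y,z')\,J\Phi^{\mathsf T}z .
\]
This is an identity between linear maps from three qubits to one. Apply it to a
purification of $\rho$ and take norms.

Let $\mathcal K$ be the two-dimensional space of forms that vanish on the top two
eigenvectors of $\rho_{uv}$. The orthogonal projection $\ph^0$ of $\ph$ onto
$\mathcal K$ satisfies $\|\ph-\ph^0\|\le\gamma^{-1/2}N(\ph)$ and
$N(\ph^0)\le N(\ph)$.

(b) Let $\psi,\psi'$ span $\mathcal K$. The quadratic
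$\det(\psi(z,\cdot),\psi'(z,\cdot))$ vanishes at some $z\in\Sp$. The two linear
forms are then dependent, so they vanish at a common $z'$. Hence
$|\ph(z,z')|\le\|\ph-\ph^0\|$.

(c) The composite has matrix $-A\adj(B)C$, where $A,B,C$ are the matrices of
$\ph_1,\ph_2^{\mathsf T},\ph_3$. Projecting $A,B,C$ onto $\mathcal K$ changes this
product by at most $\gamma^{-1/2}\sum_iN(\ph_i)$ in norm. The trilinear expression
$A\adj(B)C-C\adj(B)A$ is alternating, so it vanishes on $\mathcal K$. Polarising
the identity $A\adj(B)A=\tr(A\adj B)A-\det(A)B$ therefore gives, on $\mathcal K$,
\[
2A\adj(B)C=\tr(A\adj B)\,C+\tr(C\adj B)\,A-\tr(A\adj C)\,B .
\]
The three traces have modulus at most $1$, and the bound follows.
\end{proof}

\subsection{Hyperbolic space}

Let $\Hy$ be hyperbolic $3$-space, with boundary $\Sp$ and base point $o$ at the
centre of the Bloch ball. Put $|p|=\dist(o,p)$. An invertible $2\times2$ matrix $T$
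acts on $\Sp$. This action extends to an isometry of $\Hy$, and $\exp|To|$ is the
ratio of the singular values of $T$. Let $n_p(z)$ be the unit tangent vector at $p$
pointing to $z\in\Sp$. Let $b_z$ be the Busemann function, so that
$\nabla b_z(p)=-n_p(z)$ and $b_z(o)=0$. We use three standard facts.
\begin{description}
\item[(H1)] Let $p$ lie on the ray from $o$ to $c\in\Sp$, and let
$\vartheta_o,\vartheta_p$ be the angles between $c$ and $z$ as seen from $o$ and
$p$. Then $d(z,c)=\sin(\vartheta_o/2)$ and
$\tan(\vartheta_p/2)=\exp(|p|)\tan(\vartheta_o/2)$. Consequently $n_p$ and its
inverse are $O(\exp|p|)$-Lipschitz. Also, a translation by $\ell\le1$ along a
geodesic through $p$ moves each boundary point by an angle $O(\ell)$ as seen from $p$.
\item[(H2)] Along a unit-speed geodesic $p(t)$, put
$x_z(t)=\langle n_{p(t)}(z),p'(t)\rangle$. Then $\frac{d}{dt}b_z(p(t))=-x_z$ and
$x_z'=-(1-x_z^2)$. In particular, $1-x_z^2$ changes by a factor of at most $8$ on
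any unit interval.
\item[(H3)] As functions of the Bloch vector of $z$, $\exp b_z(p)$ is affine, and
each coordinate of $n_p(z)$ is a ratio of affine functions with positive denominator.
\end{description}

\section{Main result}\label{sec:main}

\begin{theorem}\label{thm:main}
There is a constant $C$ for which the following hold.
\begin{enumerate}
\item A randomized classical algorithm, given an instance $H$ and
$\delta\in(0,1/2]$, outputs a paired state in time polynomial in the size of $H$
and in $1/\delta$. If $E_0(H)\le\exp(-C\log^2(1/\delta))$, then the expected energy
of this state is at most $\delta$.
\item For every $k\ge1$ there is an instance $H$ on a line of $2^k$ qubits with
$E_0(H)\le2^{1-k^2}$ such that, for every $b\ge0$, every state in which each qubit
is correlated with at most $b$ others has energy at least $2^{-C(b+1)k}$.
\end{enumerate}
\end{theorem}

The algorithm need not know $\eps=E_0(H)$. Run it with $\delta=1/2,1/4,\dots$ down
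to a chosen accuracy $\delta_0$, and keep the best state. The expected energy is at
most $\delta_0+O(\exp(-\Omega(\sqrt{\log(1/\eps)})))$.

A circuit of two-qubit gates of depth $t$, applied to a product state, gives
$b\le4^t$. So part 2 shows that the loss in part 1 is optimal for every constant
depth. Part 2 concerns this class of states and is not a computational hardness
result.

Part 1 also limits quantum PCPs. For every constant $\delta>0$ there is a constant
$\eps>0$ such that distinguishing $E_0(H)\le\eps$ from $E_0(H)>\delta$ is in RP.

We derive part 1 from the next two theorems. The second shows that the loss is
polynomial when the comparison is with product states.

\begin{theorem}\label{thm:A}
There is a constant $C$ such that, for $\delta\in(0,1/2]$, every instance with
$E_0(H)\le\exp(-C\log^2(1/\delta))$ has a paired state of energy at most $\delta$.
\end{theorem}

\begin{theorem}\label{thm:B}
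There are a constant $C$ and a randomized algorithm that, given $H$ and
$\delta\in(0,1/2]$, outputs a product state in time polynomial in the size of $H$
and in $1/\delta$. If some product state has energy at most $\delta^C$, then the
output has expected energy at most $\delta$.
\end{theorem}

By adjusting $C$, it suffices to prove the upper bounds for sufficiently small
$\delta$ and with energy $O(\delta)$. We do so, and we fix
\[
\tau=\delta^{24},\qquad s=\tau^8 .
\]

\section{Coarse assignments}\label{sec:coarse}

Both proofs first locate each qubit roughly. A \emph{coarse assignment} gives each
qubit $v$ a centre $c_v\in\Sp$ and a radius $r_v\in(0,1]$. We call $v$
\emph{pinned} if $r_v<\tau^3$, and \emph{loose} otherwise. The \emph{regions} of $v$
are the cap $B(c_v,r_v)$ and, if $v$ is loose, all the sets
$\Sp\setminus B(a,\sqrt\tau\,r_v)$ with $a\in\Sp$.

The coarse assignment \emph{fits} a unit form $\ph$ on $(u,v)$ if, for every region
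$Y$ of $u$ and every region $Y'$ of $v$, we have $|\ph|<s$ somewhere on $Y\times Y'$.

A product state $(z_v)$ \emph{respects} the coarse assignment at $v$ if $z_v=c_v$
in case $v$ is pinned, and $d(z_v,c_v)\le\tau^{1/4}$ in case
$\tau^3\le r_v\le\tau^2$. Nothing is required when $r_v>\tau^2$.

\begin{lemma}\label{lem:coarse}
Suppose that a coarse assignment fits a unit form $\ph$ on $(u,v)$.
\begin{enumerate}
\item[(a)] $|\ph(c_u,c_v)|\le s+r_u+r_v$.
\item[(b)] If $u$ is loose, then $\|\ph(\cdot,c_v)\|\le(s+r_v)/(\sqrt\tau\,r_u)$.
\item[(c)] If $u$ and $v$ are loose, then both singular values of $\ph$ are at
least $s$.
\item[(d)] If $u$ or $v$ is pinned and a product state respects the coarse
assignment at both, then $|\ph(z_u,z_v)|=O(\tau^{1/4})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the Lipschitz property. For (b), let $a$ be the root of
$\ph(\cdot,c_v)$, if this form is nonzero. Some $z$ with $d(z,a)>\sqrt\tau\,r_u$ and
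some $z'\in B(c_v,r_v)$ satisfy $|\ph(z,z')|<s$. Hence
$\|\ph(\cdot,c_v)\|\sqrt\tau\,r_u\le|\ph(z,c_v)|\le s+r_v$.

For (c), let $\lambda_1\ge\lambda_2$ be the singular values. For suitable $a,a'$,
the singular value decomposition gives
$|\ph(z,z')|\ge\lambda_1d(z,a)d(z',a')-\lambda_2$. Use the regions that avoid $a$
and $a'$. Then $s+\lambda_2\ge\tau r_ur_v/\sqrt2\ge\tau^7/\sqrt2\ge2s$.

For (d), say $v$ is pinned. If $r_u>\tau^2$, then (b) gives
$|\ph(z_u,c_v)|\le2\sqrt\tau$. Otherwise use (a) and the Lipschitz property.
\end{proof}

So, once a fitting coarse assignment is found, it remains to satisfy the terms
between loose qubits while respecting it.

\section{Overview of the proof of Theorem~\ref{thm:A}}\label{sec:ovA}

Fix an $s$-net of $\Sp$. Let $\cB$ consist of the caps with centre in the net and
radius $2^js<1$, where $j\ge0$ is an integer, together with their complements. Put
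\begin{gather*}
\gamma=s^{100},\qquad K=\lfloor4\delta^{-2}\gamma^{-4}\rfloor,\qquad
L=(K+1)|\cB|,\qquad \Gamma=6\gamma^{-1/2}s^{-24},\\
\eta_1=\tfrac12\gamma\,\Gamma^{-\log_{5/4}L},\qquad
\eta_0=s^2\eta_1\,(s/2)^{\lceil\log_2(K+1)\rceil+1}.
\end{gather*}
Since $K$, $L$ and $\Gamma$ are polynomial in $1/\delta$, we have
$\eta_0=\exp(-O(\log^2(1/\delta)))$. We assume that $E_0(H)\le\delta\eta_0^2$.

\medskip\noindent\textbf{Step 1: measuring.}\quad We pass to a state with few
correlations.

\begin{proposition}\label{prop:measure}
One can discard some qubits and terms, including all terms that touch a discarded
qubit, so that the discarded weight is at most $5\delta$ and the remaining qubits
have a state $\rho$ with
\[
N(\ph_e)\le\eta_0\ \text{ for each remaining term},\qquad
\sum_{v\ne u}\|\Delta_{uv}\|^2\le\delta^{-2}\ \text{ for each remaining }u.
\]
\end{proposition}

Discarded qubits receive arbitrary states. From now on, errors refer to $\rho$.

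\medskip\noindent\textbf{Step 2: removing nearly pure blocks.}\quad Call a set of
one or two qubits a \emph{block} if the second largest eigenvalue of its marginal is
less than $\gamma$. Take a maximal family of disjoint blocks, and give each its top
eigenvector. Call the other qubits \emph{active}. By maximality, every active qubit
has $\rho_v\succeq\gamma I$, and Lemma~\ref{lem:comp}(b,c) applies to every pair of
active qubits. Let $t_v$ be a top eigenvector of $\rho_v$. An active qubit is
\emph{anchored} if the smaller eigenvalue of $\rho_v$ is less than $\gamma^{1/4}$.

\medskip\noindent\textbf{Step 3: a 2-CNF formula.}\quad Call a unit form on two
active qubits \emph{valid} if its error is at most $\eta_1$. It need not be a term of
$H$. For each active $v$ and $B\in\cB$ introduce a literal $(v,B)$, whose negation is
$(v,B^c)$. The clauses are:
\begin{enumerate}
\item $\neg(v,B)\vee\neg(v,B')$, whenever $B\cap B'=\emptyset$;
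\item $\neg(u,B)\vee\neg(v,B')$, whenever some valid form on $(u,v)$ has modulus at
least $s$ on all of $B\times B'$;
\item for each anchored $v$, one unit clause $(v,B)$, where $B\in\cB$ is a cap of
radius $s$ containing $t_v$.
\end{enumerate}

\begin{proposition}\label{prop:sat}
This formula is satisfiable.
\end{proposition}

\noindent\textbf{Step 4: propagation.}\quad The smallest true cap at each qubit
defines a coarse assignment. The loose qubits then form small components, in each of
which we propagate a single value.

\begin{proposition}\label{prop:values}
There are states $z_v\in\Sp$ for the active qubits such that the remaining terms
between active qubits have total weighted energy $O(\delta)$, and $d(z_v,t_v)\le3s$
for every anchored $v$.
\end{proposition}

These propositions imply Theorem~\ref{thm:A}. Indeed, by \eqref{eq:gentle}, a
remaining term on qubits of the chosen blocks has energy $O(\sqrt\gamma)$. Consider a
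remaining term that joins a chosen block to an active qubit $v$. Its energy is
$\langle z_v|h|z_v\rangle$ for an operator $0\preceq h\preceq I$, and
$\tr h\rho_v=O(\sqrt\gamma)$ by \eqref{eq:gentle}. If $v$ is not anchored, then
$h\preceq O(\gamma^{1/4})I$. If $v$ is anchored, then
$\langle t_v|h|t_v\rangle=O(\sqrt\gamma)$, so the energy is $O(s)$. Hence the paired
state that we have built has energy $O(\delta)$.

\section{Overview of the proof of Theorem~\ref{thm:B}}\label{sec:ovB}

Put
\[
\sigma=\delta^4,\qquad\kappa=\delta^6,\qquad\zeta=\tau^{50},\qquad R=12\log(1/\tau),
\]
and let $\Ba=\{p\in\Hy:|p|\le R\}$. We assume that some product state has energy at
most $\delta\zeta^3$. Let $D$ be a $\zeta$-net of $\Sp$. A pair $(a,b)\in D^2$ is
\emph{bad} for the term $e$ if $|\ph_e(a,b)|\ge3\zeta$.

The SDP has a unit vector $\bx_0$ and a vector $\bx_{v,a}$ for each qubit $v$ and
$a\in D$. Its constraints are
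\[
\langle\bx_{u,a},\bx_{v,b}\rangle\ge0,\qquad
\langle\bx_{v,a},\bx_{v,b}\rangle=0\ \ (a\ne b),\qquad
\sum_a\bx_{v,a}=\bx_0 .
\]
For a term $e$ on $(u,v)$, the numbers $\mu_e(a,b)=\langle\bx_{u,a},\bx_{v,b}\rangle$
form a probability distribution on $D^2$. Its marginals are
$\mu_u(a)=\|\bx_{u,a}\|^2$ and $\mu_v$. The objective is to minimise
$\sum_ew_e\mu_e(\text{bad pairs})$. Moving each qubit of the assumed product state to
the nearest point of $D$ shows that the optimum is at most $\delta\zeta$.

\medskip\noindent\textbf{Step 1.}\quad Find an SDP solution of value at most
$2\delta\zeta$. Discard the terms with $\mu_e(\text{bad pairs})>\zeta$. They have
total weight at most $2\delta$.

\medskip\noindent\textbf{Step 2.}\quad Draw a standard Gaussian vector $g$. Define
signed measures on $D$ by $G_v(a)=\langle g,\bx_{v,a}\rangle$ and
$\nu_v=\mu_v+\sigma G_v$. Put
\[
F_v(p)=\sum_{a\in D}\nu_v(a)\,b_a(p).
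\]
Let $p_v$ minimise $F_v$ over a fixed grid of points that is $(\zeta/2)$-dense in
$\Ba$. Let $c_v$ be the endpoint of a ray from $o$ through $p_v$, and let
$r_v=\min\{1,\exp(-|p_v|)/\kappa\}$.

\medskip\noindent\textbf{Step 3.}\quad If $v$ is pinned, put $z_v=c_v$. Draw a second
standard Gaussian vector $g'$. If $v$ is loose, let $z_v$ be the endpoint of the ray
from $p_v$ in the direction
\[
\xi_v=\sum_{a\in D}\langle g',\bx_{v,a}\rangle\,n_{p_v}(a).
\]

The ball $\Ba$ has volume $O(\exp(2R))$, so the grid can be taken to have size
polynomial in $1/\delta$, and the running time is as claimed.

Without the perturbation and the restriction to $\Ba$, the minimiser of $F_v$ would
be the conformal barycentre of $\mu_v$. This point commutes with M\"obius maps, but
it is unstable when $\mu_v$ is close to two atoms of mass $1/2$. The perturbation
breaks such ties consistently across the instance.

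\begin{proposition}\label{prop:fit}
For each remaining term $e$, the coarse assignment of Step 2 fits $\ph_e$ with
probability $1-O(\delta)$.
\end{proposition}

\begin{proposition}\label{prop:round}
For each remaining term $e$ on $(u,v)$, the following holds with probability
$1-O(\delta)$. The output respects the coarse assignment at $u$ and $v$, and if both
are loose, then $|\ph_e(z_u,z_v)|=O(\tau)$.
\end{proposition}

Together with Lemma~\ref{lem:coarse}(d), these give expected energy $O(\delta)$,
which is Theorem~\ref{thm:B}.

\section{Full proof of Theorem~\ref{thm:A}}\label{sec:pfA}

\subsection{Proof of Proposition~\ref{prop:measure}}

Start with a ground state and choose $p\in[0,\delta]$ uniformly. Independently with
probability $p$, measure each qubit in a uniformly random Pauli basis. Let $\rho$ be
the state of the unmeasured qubits, conditioned on the bases and outcomes.

Fix $u$, and let $f(p)\in[0,1]$ be the expected squared length of the Bloch vector of
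$\rho_u$, given $p$ and given that $u$ is not measured. Let $P^1,P^2,P^3$ be the Pauli
matrices. Suppose that we additionally measure $P^j$ on an unmeasured qubit $v$. The
$i$-th Bloch coordinate of $u$ becomes a random variable with the same mean, and its
covariance with the $\pm1$ outcome is $\tr(P^i\otimes P^j)\Delta_{uv}$. Its variance
is at least the square of this number. Summing over $i$ and averaging over $j$, the
expected squared length grows by at least $\frac43\|\Delta_{uv}\|^2$. Differentiating
in the probability of measuring each $v$, we get
\[
f'(p)\ge\Exp\Bigl[\,\sum_{v\ne u\text{ unmeasured}}\|\Delta_{uv}\|^2
\Bigm|p,\ u\text{ unmeasured}\Bigr].
\]
The average of $f'$ over $[0,\delta]$ is at most $1/\delta$. So the probability that
$u$ is unmeasured and the sum exceeds $\delta^{-2}$ is at most $\delta$. Discard such
qubits and the measured ones. The terms touching them have expected weight at most
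$4\delta$.

Measurements on other qubits do not change the expected energy of a term. Hence the
terms on unmeasured qubits with $N(\ph_e)>\eta_0$ have expected weight at most
$E_0(H)/\eta_0^2\le\delta$. Discard these too, and fix an outcome for which the
discarded weight is at most $5\delta$.\qed

\begin{lemma}\label{lem:degree}
For each active $u$, there are at most $K$ active qubits $v\ne u$ such that some unit
form on $(u,v)$ has error at most $\gamma/2$.
\end{lemma}

\begin{proof}
We have $\rho_u\otimes\rho_v\succeq\gamma^2I$. So such a form gives
$\|\Delta_{uv}\|\ge\gamma^2-\gamma^2/4\ge\gamma^2/2$. Now use
Proposition~\ref{prop:measure}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sat}}

Consider the implication graph of the clauses of types 1 and 2. It has an arc
$(v,B)\to(v,B')$ when $B\subseteq B'$. It has an arc $(u,B)\to(v,B')$ with $u\ne v$
when a valid form has modulus at least $s$ on $B\times B'^c$.

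A \emph{chain} of length $k\ge1$ consists of active qubits $u_0,\dots,u_k$, sets
$B_0,\dots,B_k\in\cB$, and valid forms $\ph_i$ on $(u_{i-1},u_i)$ such that
$|\ph_i|\ge s$ on $B_{i-1}\times B_i^c$. Consecutive qubits are distinct, but others
may coincide. The \emph{composite} of the chain is $\psi=\ph_1\circ\dots\circ\ph_k$.
By absorbing the inclusions, a path from $(u,B)$ to $(v,B')$ with $u\ne v$ gives a
chain, no longer than the path, with $(u_0,B_0)=(u,B)$ and $(u_k,B_k)=(v,B')$.

\begin{lemma}\label{lem:margin}
The composite $\psi$ of a chain is nonzero, and $|\psi|\ge s^6\|\psi\|$ on
$B_0\times B_k^c$. If the chain is split into two subchains with composites $\psi'$
and $\psi''$, then $\|\psi\|\ge s^{12}\|\psi'\|\|\psi''\|$.
\end{lemma}

\begin{proof}
Let $z\in B_0$ and $z'\in B_k^c$. Since $B_1^c\ne\emptyset$, we have
$\|\ph_1(z,\cdot)\|\ge s$. The root $y$ of this linear form is at distance at least
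$s$ from $B_1^c$, so $B(y,s/2)\subseteq B_1$. By \eqref{eq:comp} and induction,
$\psi$ has no zero on $B_0\times B_k^c$. For $k\le2$ we also get
$|\psi(z,z')|\ge s^2$, which is enough.

Let $k\ge3$, and let $y'$ be the root of $\ph_k(\cdot,z')$. As before,
$\|\ph_k(\cdot,z')\|\ge s$ and $B(y',s/2)\subseteq B_{k-1}^c$. Put
$\chi=\ph_2\circ\dots\circ\ph_{k-1}$ and $t=s/2$. Then $\chi$ has no zero on
$B(y,t)\times B(y',t)$. Hence, for every $y''\in B(y',t)$,
\[
|\chi(y,y')|\ge t\|\chi(y,\cdot)\|\ge t|\chi(y,y'')|\ge t^2\|\chi(\cdot,y'')\|.
\]
The cap $B(y',t)$ has diameter at least $t$. So, by \eqref{eq:pole}, we can choose
$y''$ with $\|\chi(\cdot,y'')\|\ge t\|\chi\|/3$. Applying \eqref{eq:comp} on both
sides now gives
\[
|\psi(z,z')|\ge s^2|\chi(y,y')|\ge s^5\|\chi\|/24\ge s^6\|\psi\|.
\]

Finally, split the chain at $u_j$. By what we have proved,
$\|\psi'(z,\cdot)\|\ge s^6\|\psi'\|$, and the root of $\psi'(z,\cdot)$ lies in $B_j$.
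So \eqref{eq:comp} gives $|\psi(z,z')|\ge s^{12}\|\psi'\|\|\psi''\|$.
\end{proof}

\begin{lemma}\label{lem:halve}
If a chain of length $k$ has $u_0\ne u_k$, then
$N(\psi)\le\eta_1\Gamma^{\log_{5/4}k}\|\psi\|$.
\end{lemma}

\begin{proof}
The case $k=1$ is the definition of a valid form. Let $k\ge2$ and
$j=\lfloor k/2\rfloor$. If one of $u_{j-1},u_j,u_{j+1}$ is outside $\{u_0,u_k\}$, split
the chain there and apply Lemma~\ref{lem:comp}(a). Otherwise these three qubits
alternate between $u_0$ and $u_k$. Then $(u_i,u_{i+1})=(u_k,u_0)$ for some
$i\in\{j-1,j\}$. Split the chain at $u_i$ and $u_{i+1}$, and apply
Lemma~\ref{lem:comp}(c).

In both cases each piece has distinct end qubits and has length at most
$\min\{k-1,\lceil k/2\rceil+1\}\le4k/5$. By Lemma~\ref{lem:margin}, the product of the
norms of the pieces is at most $s^{-24}\|\psi\|$. Thus $N(\psi)/\|\psi\|$ is at most
$\Gamma$ times the largest such ratio among the pieces, and induction applies.
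\end{proof}

\begin{lemma}\label{lem:reach}
If $(u,B)$ reaches $(v,B')$ and $u\ne v$, then some unit form on $(u,v)$ has error at
most $\gamma/2$ and modulus at least $s^6$ on $B\times B'^c$.
\end{lemma}

\begin{proof}
For paths with at most $L$ arcs, this follows from the last two lemmas and the choice
of $\eta_1$. By Lemma~\ref{lem:degree}, such paths from $(u,B)$ end on at most $K+1$
qubits, and hence on at most $L$ literals. A shortest path with $L+1$ arcs would
contain $L+1$ of these literals. So every reachable literal is within distance $L$.
\end{proof}

We can now prove the proposition. If no literal and its negation reach each other,
then the binary clauses have a solution \cite{APT79}. Suppose also that no unit clause
reaches the negation of a unit clause. Then the literals reachable from unit clauses
contain no complementary pair, and making them all true gives a solution of the whole
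formula. So it suffices to exclude these two situations.

Suppose that $(u,B)$ and $(u,B^c)$ reach each other. Since $B\not\subseteq B^c$, their
strong component contains a literal $(v,B')$ with $v\ne u$. By the symmetry of the
implication graph, it also contains $(v,B'^c)$. Take $z,z'$ from
Lemma~\ref{lem:comp}(b) for the pair $(u,v)$. After replacing $B$ and $B'$ by their
complements if necessary, we have $z\in B$ and $z'\in B'^c$. Lemma~\ref{lem:reach} now
gives a form with $s^6\le|\ph(z,z')|\le\sqrt\gamma/2$, a contradiction.

Next, let $(u,B)$ be a unit clause. We claim that if it reaches $(v,B')$, then
$t_v\in B'$. First let $v\ne u$, and take $\ph$ from Lemma~\ref{lem:reach}. As $u$ is
anchored, \eqref{eq:gentle} shows that $\rho_{uv}$ is within $O(\gamma^{1/8})$ of
$|t_u\rangle\langle t_u|\otimes\rho_v$. Also
$\rho_v\succeq\frac12|t_v\rangle\langle t_v|$. Therefore
$|\ph(t_u,t_v)|^2=O(\gamma^{1/8})<s^{12}$. Since $t_u\in B$, this forces $t_v\in B'$.

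It follows that $(u,B)$ cannot reach the negation of a unit clause on another qubit.
Nor can it reach $(u,B^c)$. Such a path would pass through some $(v,B')$ with $v\ne u$,
and by symmetry $(u,B)$ would then reach $(v,B'^c)$ as well. This would give
$t_v\in B'\cap B'^c$.\qed

\subsection{Proof of Proposition~\ref{prop:values}}

Fix a solution of the formula. For each active $v$, let $B(c_v,r_v)$ be a true cap of
least radius. If there is no true cap, put $r_v=1$ and choose $c_v$ arbitrarily.

Every region of $v$ contains a true set. This is clear for $B(c_v,r_v)$. If $v$ is
loose, then any cap of radius $\sqrt\tau\,r_v$ lies in a cap from $\cB$ of radius
between $r_v/4$ and $r_v/2$. The latter cap is false, so its complement is true. By
the clauses of type 2, the coarse assignment therefore fits every valid form. In
particular, it fits every remaining term between active qubits.

Put $z_v=c_v$ for pinned $v$. An anchored qubit has $r_v=s$, so it is pinned. Its true
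caps intersect, which gives $d(z_v,t_v)\le3s$.

Now consider the graph of remaining terms between loose qubits. We first show that its
components are small. Take a simple path with $k\le K+1$ terms. We claim that its
composite, scaled to unit norm, has error at most
\begin{equation}\label{eq:path}
\eta_0\,(2/s)^{\lceil\log_2k\rceil}\le s^3\eta_1/2 .
\end{equation}
Indeed, split the path into halves. By induction their normalised composites are
valid, so Lemma~\ref{lem:coarse}(c) shows that the composite of these two forms has
norm at least $s$. Lemma~\ref{lem:comp}(a) then proves the claim. By
Lemma~\ref{lem:degree}, every component has at most $K+1$ qubits.

We also need a uniqueness property:
\begin{itemize}
\item[$(*)$] If unit forms $\ph,\ph'$ on the same pair of loose qubits have error at
most $s^2\eta_1$, then $\ph'$ is within $3s^2$ of a multiple of $\ph$.
\end{itemize}
If not, the Gram--Schmidt process gives a unit form in their span, orthogonal to
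$\ph$, with error at most $2\eta_1/3$. Then every unit form in the span is valid. But a
two-dimensional space of complex $2\times2$ matrices contains a nonzero singular
matrix, contrary to Lemma~\ref{lem:coarse}(c).

Fix a component, and let $x$ be a qubit of largest radius in it. If $r_x<\tau$, put
$z_v=c_v$ throughout the component. This respects the coarse assignment, and by
Lemma~\ref{lem:coarse}(a) each term in the component has energy $O(\tau^2)$.

Suppose that $r_x\ge\tau$. For each $v\ne x$ in the component, let $\ph_{xv}$ be the
normalised composite of a fixed simple path from $x$ to $v$. Choose $z_x$ uniformly at
random, and let $z_v$ be the root of $\ph_{xv}(z_x,\cdot)$. This linear form has norm
at least $s$ by Lemma~\ref{lem:coarse}(c).

Let $\ph$ be a term on $(u,v)$ in the component. Transposing if necessary, we may
assume $v\ne x$. If $u=x$, then $(*)$ gives $|\ph(z_x,z_v)|\le3s^2$. Otherwise, by
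\eqref{eq:path} and Lemma~\ref{lem:comp}(a), the normalisation of $\ph_{xu}\circ\ph$
has error at most $s^2\eta_1$. Comparing it with $\ph_{xv}$ by $(*)$ and using
\eqref{eq:comp}, we get
\[
s\,|\ph(z_u,z_v)|\le|(\ph_{xu}\circ\ph)(z_x,z_v)|\le3s^2 .
\]
So every term in the component has energy $O(s^2)$.

Finally, let $v$ be a qubit of this component with $r_v\le\tau^2$.
Lemma~\ref{lem:coarse}(b) gives $\|\ph_{xv}(\cdot,c_v)\|\le2\sqrt\tau$, and hence
$d(z_v,c_v)\le2\sqrt\tau/\|\ph_{xv}(z_x,\cdot)\|$. By \eqref{eq:pole}, this exceeds
$\tau^{1/4}$ with probability at most $8\sqrt\tau$. Thus the state respects the coarse
assignment at any given qubit with probability $1-O(\sqrt\tau)$. By
Lemma~\ref{lem:coarse}(d), each term with a pinned qubit has expected energy
$O(\sqrt\tau)$. Some outcome therefore has total energy $O(\delta)$.\qed

\section{Full proof of Theorem~\ref{thm:B}}\label{sec:pfB}

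\subsection{The Gaussian perturbation}

Fix a term $e$ on $(u,v)$. Let $G_e(a,b)$ be independent centred Gaussians with
variances $\mu_e(a,b)$. The two marginals of $G_e$ have the same joint covariance as
$G_u$ and $G_v$. So, when analysing this term, we may assume that they are equal to
$G_u$ and $G_v$. Then $\nu_e=\mu_e+\sigma G_e$ has marginals $\nu_u$ and $\nu_v$. We
write $\mu(f)$ for the integral of $f$, and similarly for $G$ and $\nu$.

Call a subset of $D$ or $D^2$ \emph{simple} if it is defined by at most two polynomial
inequalities of degree at most $2$ in the Bloch coordinates. Each such inequality is
linear in a bounded number of monomials, so there are $|D|^{O(1)}$ simple sets. Let
$\cE_v$ and $\cE_e$ be the events that
\[
|G(X)|\le\Lambda\sqrt{\mu(X)}\qquad\text{for all simple }X,
\]
with subscript $v$ and $e$ respectively. By a union bound, we can choose
$\Lambda=O(\sqrt{\log(1/\delta)})$ so that each event has probability at least
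$1-\zeta$.

Suppose that $|f|\le2$ and that the sets $\{f>t\}$ and $\{f<-t\}$ are simple for all
$t\ge0$. On the relevant event, integration over $t$ and the Cauchy--Schwarz inequality
give
\begin{equation}\label{eq:conc}
|\nu(f)-\mu(f)|\le2\sigma\Lambda\sqrt{\mu(|f|)}\le\tfrac12\mu(|f|)+\omega,
\qquad\text{where }\omega=2\sigma^2\Lambda^2 .
\end{equation}
In particular, $\nu(f)\ge-\omega$ if $f\ge0$. By (H3), every function to which we apply
\eqref{eq:conc} is of this kind. Since the event covers all simple sets, the function
may depend on $g$. Note that $\omega R=o(\kappa)$ as $\delta\to0$.

\subsection{Stability of the points $p_v$}

Along a unit-speed geodesic $p(t)$, write $f(t)=F_v(p(t))$ and
$m(t)=\mu_v(1-x(t)^2)$, with $x$ as in (H2). Then $f'=-\nu_v(x)$ and
$f''=\nu_v(1-x^2)$. On $\cE_v$, \eqref{eq:conc} gives
\begin{equation}\label{eq:hess}
|f'|\le2,\qquad \tfrac12m-\omega\le f''\le\tfrac32m+\omega .
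\end{equation}
In particular, $F_v(p_v)$ is then within $\zeta$ of the minimum of $F_v$ on $\Ba$.

Call $v$ \emph{good} if $\cE_v$ holds and $F_v(q)\ge F_v(p_v)+\kappa$ for every
$q\in\Ba$ at distance $1$ from $p_v$.

\begin{lemma}\label{lem:good}
Each qubit is good with probability $1-O(\delta)$.
\end{lemma}

\begin{proof}
We omit the subscript on $G$, $\mu$ and $F$. Let $\mathcal F$ be the event that $\cE_v$
holds but $v$ is not good. On this event, take $q\in\Ba$ at distance $1$ from $p_v$
with $F(q)<F(p_v)+\kappa$. Along the segment from $p_v$ to $q$ we have
$f(0)+f(1)-2f(1/2)\le\kappa+2\zeta$. Hence $f''(t)=O(\kappa)$ for some $t\in[0,1]$, and
$m(t)=O(\kappa)$ by \eqref{eq:hess}. By Markov's inequality and (H2), points $z$ of
total $\mu$-measure at least $1/2$ have $|x_z|\ge1/2$ on the whole segment. Therefore
\begin{equation}\label{eq:var}
\|b_\bullet(q)-b_\bullet(p_v)\|_{L^2(\mu)}\ge1/3 .
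\end{equation}

Let $V(G)=\min_{p\in\Ba}(\mu+\sigma G)(b_\bullet(p))$. Let $\tilde G$ be an independent
copy of $G$, and put $\beta=3\kappa/\sigma$. Fix $G$ and average over $\tilde G$.
Evaluating at a minimiser for $G$ shows that $\Exp V(G+\beta\tilde G)\le V(G)$.

On $\mathcal F$ we can instead take the better of $p_v$ and $q$. By \eqref{eq:var}, the
added term $\sigma\beta\tilde G(b_\bullet(p))$ differs between these two points by a
centred Gaussian of standard deviation at least $\kappa$. So on $\mathcal F$ we get
$\Exp V(G+\beta\tilde G)\le V(G)+\zeta-c\kappa$, where $c=\Exp(Z-1)^+>0$ for a standard
Gaussian $Z$. Averaging over $G$ as well,
\[
c\kappa\Pr(\mathcal F)\le\zeta+\Exp V(G)-\Exp V(G+\beta\tilde G).
\]

Now $G+\beta\tilde G$ has the same law as $\sqrt{1+\beta^2}\,G$. Hence the difference of
the two expectations is at most
$\frac12\sigma\beta^2\,\Exp\sup_{p\in\Ba}|G(b_\bullet(p))|$. The functions
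$b_\bullet(p)$ are bounded by $R$ and have simple level sets, so the expected supremum
is $O(R\Lambda)$. Thus
$\Pr(\mathcal F)=O(\zeta/\kappa+\kappa R\Lambda/\sigma)=O(\delta)$.
\end{proof}

\begin{lemma}\label{lem:growth}
Let $v$ be good, and consider a unit-speed geodesic in $\Ba$ starting at $p_v$.
\begin{enumerate}
\item[(a)] $f'(t)\ge\kappa/2$ for $t\ge1$.
\item[(b)] If $v$ is loose, then $|p_v|\le R-1-\log(1/s)$ and
\[
|f'(0)|\le2\sqrt\zeta,\qquad m(0)\ge\kappa/8,\qquad
f'(t)\ge\kappa\min\{t,1\}/20-2\sqrt\zeta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $f'\ge\kappa$ somewhere in $[0,1]$. Also $f''\ge-\omega$, and the geodesic
has length at most $2R$.

(b) A loose qubit has $\exp|p_v|\le1/(\kappa\tau^3)=\tau^{-13/4}$, which gives the bound
on $|p_v|$. So the geodesic can be extended to $[-1,1]$ within $\Ba$. As $|f''|\le2$ and
$f(0)$ is within $\zeta$ of the minimum, $|f'(0)|\le2\sqrt\zeta$. Next,
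\[
\kappa\le f(1)-f(0)\le2\sqrt\zeta+\tfrac34\max_{[0,1]}m+\tfrac12\omega ,
\]
so $\max_{[0,1]}m\ge\kappa$. By (H2), $m\ge\kappa/8$ on $[0,1]$, and so
$f''\ge\kappa/20$ there. Together with (a), this gives the last bound.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:fit}}

We first show that every region $Y$ of a good qubit $v$ satisfies
\begin{equation}\label{eq:majority}
\nu_v(Y)-\nu_v(Y^c)\ge\kappa/4 .
\end{equation}
If $Y=\Sp$, this follows from \eqref{eq:conc}. Otherwise we choose a unit segment in
$\Ba$ from $p_v$ to a point $q$ as follows.
\begin{itemize}
\item If $Y=B(c_v,r_v)$ with $r_v<1$, go towards $o$. By (H1), the angle $\vartheta_q$
between $c_v$ and any $z\in Y^c$ satisfies
$\tan(\vartheta_q/2)\ge\exp(|p_v|-1)\,r_v\ge1/(3\kappa)$.
\item If $Y^c=B(a,\sqrt\tau\,r_v)$ and $v$ is loose, go towards $a$. By (H1), the angle
at $q$ between $a$ and any $z\in Y^c$ is
$O(\exp(|p_v|)\sqrt\tau\,r_v)=O(\sqrt\tau/\kappa)=O(\kappa)$.
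\end{itemize}
In both cases, all of $Y^c$ is seen from $q$ within an angle $O(\kappa)$ of the
direction of travel. So $x=x(1)$ satisfies $1-x=O(\kappa^2)$ on $Y^c$. Now
\[
1_Y-1_{Y^c}=-x+(1+x)1_Y-(1-x)1_{Y^c}.
\]
By Lemma~\ref{lem:growth}(a) and \eqref{eq:conc}, the $\nu_v$-integral of the right side
is at least $\kappa/2-2\omega-O(\kappa^2)$. This proves \eqref{eq:majority}.

Now suppose that $\cE_e$ holds and that $u$ and $v$ are good. This has probability
$1-O(\delta)$. Let $Y,Y'$ be regions of $u,v$. Adding \eqref{eq:majority} for the two
gives
\[
\nu_e(Y\times Y')-\nu_e(Y^c\times Y'^c)\ge\kappa/4 .
\]
By \eqref{eq:conc}, $\mu_e(Y\times Y')\ge\frac23(\kappa/4-2\omega)>\zeta$. So
$Y\times Y'$ contains a pair that is not bad, and at this pair $|\ph_e|<3\zeta<s$.\qed

\subsection{Proof of Proposition~\ref{prop:round}}

Condition on an outcome in which $\cE_e$ holds and $u,v$ are good. We have just seen that
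the coarse assignment then fits $\ph_e$. The remaining randomness is $g'$. For loose $v$,
the vector $\xi_v$ is a centred Gaussian in three dimensions with $\Exp\|\xi_v\|^2=1$. So
$\delta\le\|\xi_v\|\le1/\delta$ with probability $1-O(\delta)$.

\subsubsection*{Respecting the coarse assignment}

Let $\tau^3\le r_v\le\tau^2$, so that $\exp|p_v|\ge\tau^{-2}$. Let $\xi_v^\perp$ be the
component of $\xi_v$ orthogonal to $n_{p_v}(c_v)$. If $d(z_v,c_v)>\tau^{1/4}$, then by
(H1) the vector $\xi_v$ is within an angle $2\tau$ of $-n_{p_v}(c_v)$. In that case
$\|\xi_v^\perp\|\le2\tau\|\xi_v\|$.

On the other hand, $\Exp\|\xi_v^\perp\|^2$ equals $m(0)$ for the geodesic towards $c_v$,
which is at least $\kappa/8$ by Lemma~\ref{lem:growth}(b). Hence
$\|\xi_v^\perp\|\le2\tau/\delta$ has probability $O(\tau/(\delta\sqrt\kappa))=O(\delta)$.
So the output respects the coarse assignment at $v$ with probability $1-O(\delta)$. The
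same holds at $u$.

\subsubsection*{Terms between loose qubits}

Let $u$ and $v$ be loose, and let $T=J\Phi_e$. Then $Tb$ is the root of $\ph_e(\cdot,b)$.
By Lemma~\ref{lem:coarse}(c),
\begin{equation}\label{eq:T}
s\,d(a,Tb)\le|\ph_e(a,b)|\le d(a,Tb)\qquad(a,b\in\Sp),
\end{equation}
and $|To|\le\log(1/s)$. So $q=Tp_v$ lies in $\Ba$ by Lemma~\ref{lem:growth}(b). We show
that $q$ is close to $p_u$.

If $(a,b)$ is not bad, then \eqref{eq:T} and (H1) give
\[
\|n_q(a)-n_q(Tb)\|=O(\exp(R)\,\zeta/s)=O(\tau^{30}).
\]
Bad pairs have $\mu_e$-measure at most $\zeta$. Apply the first inequality of
\eqref{eq:conc} to each coordinate of $n_q(a)-n_q(Tb)$. This shows that its
$\nu_e$-integral has norm $O(\tau^{15})$.

The integral of $n_q(a)$ is $-\nabla F_u(q)$. Since $T$ is an isometry, the integral of
$n_q(Tb)$ has norm $\|\nabla F_v(p_v)\|\le2\sqrt\zeta$. Hence
$\|\nabla F_u(q)\|=O(\tau^{15})$. The last bound of Lemma~\ref{lem:growth}(b), applied to
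$u$ and the geodesic from $p_u$ to $q$, gives $\dist(q,p_u)=O(\tau^{14})$.

Let $U$ be $T$ followed by the translation from $q$ to $p_u$ along their geodesic. Then
$Up_v=p_u$. By (H1), for every $b\in\Sp$ the points $Ub$ and $Tb$ are within an angle
$O(\tau^{14})$ as seen from $p_u$. Therefore
\[
\Exp\|\xi_u-dU(\xi_v)\|^2=\sum_{a,b}\mu_e(a,b)\,\|n_{p_u}(a)-n_{p_u}(Ub)\|^2
=O(\tau^{28}).
\]
With probability $1-O(\delta)$ we have both $\|\xi_u-dU(\xi_v)\|\le\tau^{14}/\delta$ and
$\|\xi_u\|\ge\delta$. The ray from $p_u$ in the direction $dU(\xi_v)$ ends at $Uz_v$. So,
as seen from $p_u$, the points $z_u$, $Uz_v$ and $Tz_v$ are within an angle
$O(\tau^{13})$ of each other. By (H1) and \eqref{eq:T},
\[
|\ph_e(z_u,z_v)|\le d(z_u,Tz_v)=O(\exp(R)\,\tau^{13})=O(\tau).\tag*{\qed}
\]

\section{Proof of Theorem~\ref{thm:main}}\label{sec:final}

\subsection{The algorithm}

Theorem~\ref{thm:A} provides a paired state, whereas Theorem~\ref{thm:B} needs a product
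state. To connect them, we add a qubit for each candidate pair, which records whether the
pair is to be entangled.

Let $\beta$ be a sufficiently large fixed power of $\delta$. If $C$ is large enough, then
Theorem~\ref{thm:A} gives a paired state of energy at most $\beta^3$. For a pair $P$ of
qubits, let $H_P$ be the weighted sum of the terms on $P$, and let $w_P$ be their total
weight. Call $P$ \emph{rigid} if every product state gives $H_P$ energy greater than
$\sqrt\beta\,w_P$. A grid search decides this up to a factor of $2$ in the threshold,
which is enough below. Compute a matching $M$ of rigid pairs with maximum total weight.

Build an instance $H'$ with a new qubit $f_P$ for each $P\in M$. Replace the terms on
$P\in M$ by the term $|0\rangle\langle0|$ on $f_P$, with weight $w_P$. Keep all other
terms. For each kept term $\ph_e$ on $(u,v)$, add the following terms with weight $w_e$:
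\begin{itemize}
\item if $u\in P\in M$, the term $|1\rangle\langle1|\otimes\Phi_e^\dagger\Phi_e$ on
$(f_P,v)$, and symmetrically for $v$;
\item if $u\in P\in M$ and $v\in P'\in M$, the term $|11\rangle\langle11|$ on
$(f_P,f_{P'})$.
\end{itemize}
On a product state, the first of these has energy
$|\langle1|z_{f_P}\rangle|^2\,\|\ph_e(\cdot,z_v)\|^2$. The total weight is at most $4$, so
rescaling changes only constants.

\begin{lemma}\label{lem:flags}
The instance $H'$ has a product state of energy $O(\sqrt\beta)$.
\end{lemma}

\begin{proof}
Take the paired state of energy at most $\beta^3$. Whenever the marginals of a two-qubit
factor have an eigenvalue below $\beta$, replace that factor by its leading Schmidt term.
The energy of a term on this pair changes from $E$ to at most $4E+4\beta$. The energy of
any other term grows by a factor of at most $4$ in total. So the new state has energy
$O(\beta)$.

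Let $M^*$ be the set of two-qubit factors that remain, and let $z_v$ be the states of the
qubits not covered by $M^*$. Covered qubits have marginals at least $\beta I$. This has
two consequences. The terms joining different pairs of $M^*$ have total weight at most
$\beta$. The terms with $u$ covered and $v$ uncovered satisfy
$\sum w_e\|\ph_e(\cdot,z_v)\|^2=O(\beta^2)$.

A pair outside $M^*$ has a product marginal, so the rigid pairs outside $M^*$ have total
weight $O(\sqrt\beta)$. The rigid pairs in $M^*$ form a matching. By the choice of $M$,
the rigid pairs outside $M$ also have total weight $O(\sqrt\beta)$.

Keep the states $z_v$. Give each $P\in M^*$ the best product state for $H_P$. Set $f_P$ to
$|1\rangle$ if $P\in M\cap M^*$, and to $|0\rangle$ otherwise. The terms
$|0\rangle\langle0|$ cost $O(\sqrt\beta)$. The kept terms on pairs of $M^*$ cost
$O(\sqrt\beta)$, since such a pair is either not rigid or is rigid and outside $M$. By the
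bounds above, all other kept terms and all added terms cost $O(\beta)$.
\end{proof}

Apply Theorem~\ref{thm:B} to $H'$. By the choice of $\beta$, it returns a product state
$(z_v)$ of expected energy $O(\delta)$. For each $P\in M$ with
$|\langle1|z_{f_P}\rangle|^2\ge1/2$, replace the state on $P$ by a ground state of $H_P$.
Drop the new qubits and output the resulting paired state.

The terms on replaced pairs cost at most $\sum_PE_0(H_P)\le E_0(H)\le\beta^3$. If $P\in M$
is not replaced, its terms cost at most $w_P$, which is at most twice the cost of its term
$|0\rangle\langle0|$. A kept term with no replaced qubit has the same energy as in $H'$. If
only $u$ is replaced, its energy is at most $\|\ph_e(\cdot,z_v)\|^2$, and if both qubits are
replaced, it is at most $1$. In either case this is at most four times the energy of an
added term. So the expected energy is $O(\delta)$, which proves part 1.

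\subsection{The lower bound}

Let $n=2^k$, $\theta=1/n$ and $a=\sqrt{1-\theta^2}\,|0\rangle+\theta|1\rangle$. On qubit
$i\in\{1,\dots,n\}$ put $P_i=|1\rangle\langle1|$ and $Q_i=I-|a\rangle\langle a|$. Put
$P_0=Q_{n+1}=I$, and let
\[
H=\frac1{n+1}\sum_{i=0}^nP_iQ_{i+1}.
\]

\subsubsection*{A state of low energy}

An \emph{East move} on a binary string flips the first bit, or flips a bit whose
predecessor is $1$. Let $\Omega$ be the set of strings of length $n$ that can be reached
from the zero string by East moves, using only strings with at most $k$ ones. Chung,
Diaconis and Graham \cite{CDG01} proved that the furthest position at which such a string
can have a one is $2^k-1$.

Let $\psi$ be the projection of $a^{\otimes n}$ onto the span of $\Omega$. Then
$P_n\psi=0$ and $\|\psi\|^2\ge(1-\theta^2)^n\ge1/2$. For $i<n$, the term $P_iQ_{i+1}$ is a
direct sum of zeros and of copies of $I-|a\rangle\langle a|$. There is one copy for each
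two strings related by an East move at position $i+1$. If both strings or neither lie in
$\Omega$, then this copy annihilates the corresponding part of $\psi$. If exactly one lies
in $\Omega$, then that string has exactly $k$ ones. Hence
\[
\langle\psi|P_iQ_{i+1}|\psi\rangle\le\binom nk\theta^{2k}\le2^{-k^2},
\]
and $E_0(H)\le2^{1-k^2}$.

\subsubsection*{States with few correlations}

Now let $\psi$ be a purification of a state in which each qubit is correlated with at most
$b$ others. Put $\eta=\max_i\|P_iQ_{i+1}\psi\|$. For $1\le j\le n$, the least eigenvalue of
$P_j+Q_j$ is $1-\sqrt{1-\theta^2}\ge\theta^2/2$. So every vector $\chi$ satisfies
\begin{equation}\label{eq:PQ}
\|P_j\chi\|+\|Q_j\chi\|\ge\theta\|\chi\|/\sqrt2 .
\end{equation}
Taking $\chi=P_iQ_{j+1}\psi$ with $i<j$ gives
$\|P_iQ_{j+1}\psi\|\le(\sqrt2/\theta)(\eta+\|P_iQ_j\psi\|)$. By induction,
\[
\|P_iQ_j\psi\|\le(3/\theta)^{j-i-1}\eta\qquad(0\le i<j\le n+1).
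\]

Suppose that $\eta<(\theta/3)^{b+2}$. Call $i\in\{0,\dots,n\}$ \emph{occupied} if
$\|P_i\psi\|\ge\theta/3$. Since $0$ is occupied, there is a largest occupied $i$. Choose $j$
with $i<j\le\min\{i+b+1,n+1\}$ that is not correlated with $i$, regarding $0$ and $n+1$ as
correlated with nothing. Then
\[
\|P_i\psi\|\,\|Q_j\psi\|=\|P_iQ_j\psi\|<\theta^2/9,
\]
so $\|Q_j\psi\|<\theta/3$. Thus $j\le n$, and \eqref{eq:PQ} shows that $j$ is occupied.
This contradicts the choice of $i$. The energy is therefore at least
$(\theta/3)^{2b+4}/(n+1)=2^{-O((b+1)k)}$, which proves part 2.\qed

\section{Conclusion}

We have shown that {\sc Quantum 2-Sat} is robustly satisfiable, and that its optimal loss
for states of constant depth is $\exp(-\Theta(\sqrt{\log(1/\eps)}))$. Two questions remain.
Our lower bound does not exclude an algorithm with polynomial loss that outputs a more
entangled state, or that only estimates the energy, and we do not know whether one exists.
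Also, we have made no attempt to optimise the exponent in Theorem~\ref{thm:B}, and it would
be interesting to know whether loss $O(\sqrt\eps)$ can be achieved against product states.

\end{document}
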